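# Real rank zero does not imply comparison

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a simple, separable, unital, approximately subhomogeneous C\*-algebra with real rank zero, stable rank one and a unique tracial state, in which strict comparison of projections fails. In particular, simple nuclear C\*-algebras of real rank zero need not be $\mathcal Z$-stable. We also show that every separable unital C\*-algebra embeds in one of real rank zero without changing the comparison of its projections, and that simplicity can be preserved. This gives negative answers to the separativity problem for exchange rings and to the finite/infinite dichotomy problem for simple C\*-algebras of real rank zero.

## 1. Introduction

Does an abundance of projections force good comparison theory? Pasnicu and Perera [PP] prove comparison theorems for algebras with the ideal property and finitely many extremal quasitraces, assuming in addition strict comparison of projections or almost unperforation. Real rank zero is much stronger than the ideal property. Even for simple algebras of real rank zero, it has been unknown whether these assumptions are automatic.

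**Previous results.** Villadsen constructed simple AH algebras with perforated $K_0$ [V1] and with arbitrary stable rank [V2]. Rørdam constructed a simple algebra with a finite and an infinite projection [R1], and showed that it does not have real rank zero [R3]. For simple AH algebras with diagonal connecting maps, real rank zero does imply strict comparison [Ni]. Liu and Zhang [LZ] recently found algebras of real rank zero that fail cancellation or near unperforation, but these are non-simple and $\mathcal Z$-stable.

The following questions are recorded as open in [STW, Problems XXIX and XXX] and [ABCPV, Chapter 1].

- Does every simple C\*-algebra of real rank zero have strict comparison?
- Is every simple, separable, nuclear, non-elementary C\*-algebra of real rank zero $\mathcal Z$-stable? By the recent proof of the Toms–Winter conjecture [E+], this is the nuclear case of the first question.
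- Is every simple C\*-algebra of real rank zero stably finite or purely infinite?
- Is every C\*-algebra of real rank zero *separative*, meaning that $p\oplus p\sim p\oplus q\sim q\oplus q$ implies $p\sim q$? This was asked for all exchange rings in [AGOP].

We answer all four negatively.

**Theorem A.** *There is a simple, separable, unital, approximately subhomogeneous C\*-algebra $B$ with real rank zero, stable rank one and a unique tracial state $\tau$, together with a projection $q\in M_4(B)$, such that*
$$\tau(q)=2,\qquad 1_4\precsim q\oplus q\oplus q,\qquad [q]-[1]\notin K_0(B)^+ .$$

Thus $B$ is nuclear and satisfies the UCT, but $K_0(B)$ is not weakly unperforated. The algebra fails strict comparison of projections, and also the weak strict comparison of [PP]. It is not $\mathcal Z$-stable [R2], and so has infinite nuclear dimension [Wi].

**Theorem B.** *Every separable unital C\*-algebra $A$ embeds unitally in a separable C\*-algebra $B$ of real rank zero such that $\operatorname{sr}(B)\ge\operatorname{sr}(A)$ and, for all projections $p,q$ in matrix algebras over $A$,*
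$$p\precsim q\text{ over }B\iff p\precsim q\text{ over }A,\qquad p\sim q\text{ over }B\iff p\sim q\text{ over }A .$$
*If $A$ is simple, then $B$ can be chosen simple.*

**Corollary C.** *Among separable unital C\*-algebras of real rank zero there exist:*

1. *a simple one with a nonzero finite projection and an infinite projection;*
2. *simple, stably finite ones of arbitrarily large stable rank;*
3. *a non-separative one. In particular, there is a non-separative exchange ring.*

We do not claim nuclearity in Theorem B or Corollary C. Nor do we settle the AH case of Theorem A, or separativity for von Neumann regular rings.

**Methods.** Theorem A starts from Villadsen's Euler class obstruction. We ask whether a virtual bundle has a *coherently multiplicative* Euler class on the moduli space of all finite-dimensional representations, the space used in deformation K-theory [La]. A descent lemma shows that this refined obstruction survives the adjunction of projections. The obstruction is always visible in bounded dimension, which keeps the construction subhomogeneous.

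Theorem B has an independent, elementary proof, by a separation argument in the spirit of the S-procedure of control theory. It is a C\*-analogue of Wehrung's embedding theorem for refinement monoids [We].

Throughout, C\*-algebras and their homomorphisms are unital.

## 2. Multiplicative classes and descent

In Sections 2–4, representations are finite-dimensional, and the zero representation is allowed.

### 2.1. Monoids and points

Spaces are taken up to weak equivalence. Limits, colimits and tensor products of spaces and chain complexes are homotopical. A *monoid* is an $E_\infty$-space, and a *ring* is an $E_\infty$-algebra over $\mathbb Q$. The rational chains on a monoid $X$ form a ring $\mathbb Q[X]$ with $\pi_*\mathbb Q[X]=H_*(X;\mathbb Q)$.

We use three standard facts [Lu]:

- Pushouts of monoids, and of rings, are relative tensor products.
- The functor $X\mapsto\mathbb Q[X]$ preserves colimits and takes finite products to tensor products.
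- A free ring on homogeneous generators has free graded-commutative homotopy.

Fix $u$ of degree $2$. A *field* is a $\mathbb Q[u^{\pm1}]$-algebra $L$ with $\pi_*L=\Bbbk[u^{\pm1}]$, where $\Bbbk$ is an ordinary field in degree $0$. The next lemma is known; compare [Ma].

**Lemma 2.1.** *Every nonzero $\mathbb Q[u^{\pm1}]$-algebra $R$ maps to a field.*

*Proof.* If $x\in\pi_*R$ is a nonunit of even degree, then $R\otimes_{\mathbb Q[x]}\mathbb Q$ is the cofibre of multiplication by $x$, so it is nonzero. If $x$ has odd degree, the exterior algebra $\Lambda(x)$ is an extension of two shifts of the module $\mathbb Q$, so $R\otimes_{\Lambda(x)}\mathbb Q\ne0$. Filtered colimits of nonzero rings are nonzero. By transfinite iteration we reach a nonzero ring in which all odd elements and all even nonunits vanish. ∎

A *point* of a monoid $X$ is a ring map $\chi:\mathbb Q[X]\to L$ to a field. Points pull back along monoid maps. Points with the same target can be multiplied, using the diagonal of $X$. We freely enlarge $L$ by mapping it to another field.

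Let $\mathcal V=\coprod_nBU(n)$ be the monoid of finite-dimensional Hilbert spaces under direct sum. Let $\mathcal K=\mathbb Z\times BU$ be its group completion.

### 2.2. Descent

Given monoid maps $r,s:X\to\mathcal V$, put
$$X'=X\times_{\mathcal V\times\mathcal V}\mathcal V .$$
This is the monoid of objects $x$ of $X$ together with a unitary $r(x)\to s(x)$. Let $X'_m$ be the part where these spaces have dimension $m$.

**Lemma 2.2.** *Let $\chi':\mathbb Q[X']\to L$ be a point that is nonzero on some $\theta\in H_{2e}(X'_m;\mathbb Q)$ with $m\ge1$. After enlarging $L$, the point $\chi'$ is the pullback of a point of $X$.*

*Proof.* Put $X^{\rm st}=X\times_{\mathcal K\times\mathcal K}\mathcal K$. Let $X_=\subseteq X$ be the union of the components on which $\dim r=\dim s$. We extend $\chi'$ along each of the maps
$$X'\to X^{\rm st}\to X_=\to X .$$

*Step 1.* Choose $j\ge 1$ with $jm>e$. For $S\subseteq\{1,\dots,j\}$, let $X_S$ be the fibre product parametrizing tuples
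$$(x,V_1,\dots,V_{j-1},\gamma_1,\dots,\gamma_j),\qquad x\in X,\quad V_i\in\mathcal V .$$
Here $V_0=r(x)$ and $V_j=s(x)$, and $\gamma_i$ is a path from $V_{i-1}$ to $V_i$. The path lies in $\mathcal K$ if $i\in S$, and in $\mathcal V$ otherwise. These monoids form a cube over $X$, with $X_\varnothing\simeq X'$ and $X_{\{i\}}\simeq X^{\rm st}$.

Let $C$ be the total cofibre of $S\mapsto\mathbb Q[X_S]$. It is a $\mathbb Q[X']$-module, graded by the common dimension $n$ of the $V_i$. Over a fixed $(x,V_1,\dots,V_{j-1})$ of dimension $n$, the cube of fibres is the product of $j$ copies of the arrow $U(n)\to U$. Hence $C_n$ is the colimit of a local system with fibre
$$\operatorname{cofib}\big(\mathbb Q[U(n)]\to\mathbb Q[U]\big)^{\otimes j}.$$
Since $H_i(U,U(n))=0$ for $i\le2n$, it follows that
$$\pi_iC_n=0\qquad\text{for } i<j(2n+1).$$

Multiplication by $\theta^k$ maps $\pi_iC_n$ to $\pi_{i+2ek}C_{n+mk}$, which vanishes for large $k$ because $jm>e$. Thus $C[\theta^{-1}]=0$. As $\theta$ is invertible in $L$, we obtain $L\otimes_{\mathbb Q[X']}C=0$.

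The cube $L\otimes_{\mathbb Q[X']}\mathbb Q[X_S]$ therefore has zero total cofibre. Its initial vertex is $L\neq0$, so some vertex with $S\ne\varnothing$ is nonzero. Map that vertex to a field by Lemma 2.1, and restrict to $X_{\{i\}}$ for some $i\in S$. This extends $\chi'$ to $X^{\rm st}$.

*Step 2.* The monoid $X^{\rm st}$ is the fibre of $s-r:X_=\to BU$. So $X_=$ is the homotopy quotient of $X^{\rm st}$ by $\Omega BU=U$, and
$$\mathbb Q[X_=]=\mathbb Q[X^{\rm st}]\otimes_{\mathbb Q[U]}\mathbb Q .$$
The ring $\mathbb Q[U]$ is free on generators of odd degree, and a field has no odd homotopy. The restriction of our point to $\mathbb Q[U]$ is therefore homotopic to the augmentation. Hence the point extends to $X_=$.

*Step 3.* Grade $\mathbb Q[X]$ by $\dim s-\dim r$. Its degree zero part is $\mathbb Q[X_=]$, which is thus a module summand. So $L\otimes_{\mathbb Q[X_=]}\mathbb Q[X]\ne0$, and Lemma 2.1 finishes the proof. ∎

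### 2.3. Representations

For a C\*-algebra $A$, put
$$\mathcal R(A)=\coprod_{n\ge0}\operatorname{Hom}(A,M_n)\times_{U(n)}EU(n).$$
This is the classifying space of the topological groupoid of representations, and it is a monoid under direct sum. In the same way we form monoids of representations equipped with auxiliary Hilbert spaces and linear maps.

A *family* $\xi$ in such a monoid $X$ is a map to $X$ from a finite connected CW complex $Y$. For $X=\mathcal R(A)$, it is given by a Hermitian bundle $E_\xi$ with a continuous fibrewise action of $A$, and it induces $\xi_*:K_0(A)\to K^0(Y)$. Families can be added, and tensored with vector bundles. A single object is a family over a one-point space.

A point $\chi$ determines a class in $\prod_iH^{2i}(X;\Bbbk)$. Let $\ell$ be the universal line bundle on $\mathbb{CP}^\infty$, with $z=c_1(\ell)$. Pulling the class back along $\xi\otimes\ell$ gives
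$$\chi(\xi)\in H^{\rm ev}(Y;\Bbbk)[[z]],\qquad \chi(\xi\oplus\eta)=\chi(\xi)\chi(\eta).$$

The hypothesis of Lemma 2.2 holds whenever $\chi'(\xi)\ne0$ for some object $\xi$ of $X'_m$ with $m\ge1$. Indeed, if the coefficient of $z^e$ is nonzero, take for $\theta$ the image of $[\mathbb{CP}^e]$.

The ring $\mathbb Q[\mathcal V]$ is free on $H_*(\mathbb{CP}^\infty;\mathbb Q)$. So homotopy classes of $L$-valued points of $\mathcal V$ correspond bijectively to series $f\in\Bbbk[[z]]$. On a bundle $E$ with Chern roots $t_i$, the point $f$ has the value
$$f(E)=\prod_if(z+t_i).\tag{2.1}$$

## 3. The obstruction and its permanence

For $v\in K^0(Y)\otimes\mathbb Q$, put
$$\Omega(v)=\sum_{j\ge0}(-1)^jj!\operatorname{ch}_j(v)z^{-j-1}.$$
This is linear in $v$, and $\Omega(E)=\sum_i(z+t_i)^{-1}$. For invertible $F\in H^{\rm ev}(Y;\Bbbk)((z))$, write $\mathrm D F=F^{-1}\partial_zF$.

**Definition.** A point $\chi$ of $\mathcal R(A)$ *represents* $v\in K_0(A)\otimes\mathbb Q$ if, for every family $\xi$, the series $\chi(\xi)$ is invertible as a Laurent series and
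$$\mathrm D\chi(\xi)=\Omega(\xi_*v).$$

Every class $[p]\in K_0(A)^+$ is representable: pull back the point $f(z)=z$ along $\pi\mapsto\operatorname{ran}\pi(p)$. If $\chi$ represents $v$ and $\pi$ is a single representation, then
$$\chi(\pi)=\kappa z^{\operatorname{rank}\pi_*v}\quad\text{for some }\kappa\in\Bbbk^\times.\tag{3.1}$$
In particular, this rank is a nonnegative integer. Equation (3.1) supplies the hypothesis of Lemma 2.2 in each application below.

**Definition.** Let $A$ be separable, let $\beta\in K_0(A)$ have rank zero in every representation, and let $c>0$. The pair $(A,\beta)$ is *$c$-obstructed* if $\beta+\rho[1]$ is not representable for any rational $\rho<c$.

Such an $A$ has a nonzero representation, since otherwise every class would be representable. We keep the name $\beta$ for its images under homomorphisms.

**Lemma 3.1.** *Let $q$ be the projection over $C(S^2\times S^2)$ given by the sum of the two coordinate Hopf bundles, and put $\beta=[q]-2[1]$. Then $(C(S^2\times S^2),\beta)$ is $2$-obstructed.*

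*Proof.* Suppose $\chi$ represents $\beta+\rho[1]$. By (3.1), $\rho$ is an integer. Let $\xi$ be the family of point evaluations, and let $t_1,t_2$ be the first Chern classes of the Hopf bundles. Solving the differential equation gives
$$\chi(\xi)=\gamma\,z^{\rho-2}(z+t_1)(z+t_2),$$
where $\gamma$ is a unit of $H^{\rm ev}(S^2\times S^2;\Bbbk)$. This is a power series and $\gamma t_1t_2\ne0$, so $\rho\ge2$. ∎

For the rest of this section, **$(A,\beta)$ is $c$-obstructed**.

### 3.1. Bounded dimension

**Lemma 3.2.** *Some subhomogeneous quotient of $A$ is $c$-obstructed.*

*Proof.* Let $A^{(N)}$ be the quotient of $A$ by the common kernel of its representations of dimension at most $N$. It is subhomogeneous. The monoids $\mathcal R(A^{(N)})$ and $\mathcal R(A)$ agree in dimensions at most $N$, so $\mathcal R(A)=\operatorname{colim}_N\mathcal R(A^{(N)})$.

Suppose that no $A^{(N)}$ is $c$-obstructed. Fix a representation of dimension $d\ge1$. For $N\ge d$, equation (3.1) confines the offending values of $\rho$ to the finite set $d^{-1}\mathbb Z\cap[0,c)$. Hence one class $v=\beta+\rho[1]$ with $\rho<c$ is representable over infinitely many $A^{(N)}$, and so, by pullback, over all of them. Choose representing points with values in fields $L_N$.

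The compatible maps $\mathbb Q[\mathcal R(A^{(N)})]\to\prod_{M\ge N}L_M$ give a map
$$\mathbb Q[\mathcal R(A)]\longrightarrow\operatorname*{colim}_N\prod_{M\ge N}L_M\ne0 .$$
Compose it with a map to a field to obtain a point $\chi$.

Every family $\xi$ comes from $A^{(N)}$ for all large $N$. The equation $\partial_z\chi(\xi)=\Omega(\xi_*v)\chi(\xi)$ is a collection of rational linear equations among coefficients, so it is preserved. The units $\kappa$ in (3.1) give a unit in the target, so $\chi(\xi)$ is invertible. Thus $\chi$ represents $v$, a contradiction. ∎

### 3.2. Adjoining a projection

**Proposition 3.3.** *Let $a\in A$ be self-adjoint, and suppose $\pi_0(a)$ is not invertible for some representation $\pi_0$. Put $b_\pm=(\pm a-1)_+$. Let $A'$ be the universal C\*-algebra generated by $A$, a projection $P$ and elements $y_\pm$ with*
$$y_\pm^*y_\pm=b_\pm,\qquad Py_+=y_+,\qquad Py_-=0.\tag{3.2}$$
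*Then $(A',\beta)$ is $c$-obstructed.*

*Proof.* We use three monoids. In each, $\pi$ is a representation of $A$ on a space $H$, and braces denote spectral subspaces of $\pi(a)$.

- $X$ consists of tuples $(\pi,H_+,H_-,x_+,x_-)$, where $x_\pm:H\to H_\pm$ is linear and injective on $\{\pm a\ge1\}$.
- $X'$ consists of such tuples together with a unitary $H_+\oplus H_-\to H$.
- $\bar X$ consists of triples $(\pi,Q,x)$, where $x:H\to Q$ is linear and injective on $\{|a|\ge1\}$.

*Step 1: a monoid map $X'\to\mathcal R(A')$.* Identify $H$ with $H_+\oplus H_-$, and let $P$ project onto $H_+$. Put $y_\pm=w_\pm b_\pm^{1/2}$, where $w_\pm$ is the polar part of $x_\pm b_\pm$. The initial space of $w_\pm$ is the range of $b_\pm$, so (3.2) holds.

To see continuity, drop the signs. The operator $wb^{1/2}$ differs from the continuous function $xb(|xb|+\varepsilon)^{-1}b^{1/2}$ by at most $\|\varepsilon(|xb|+\varepsilon)^{-1}b^{1/2}\|$. This bound is continuous and tends to zero pointwise as $\varepsilon\to0$. Hence $wb^{1/2}$ is continuous.

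*Step 2: a pushout.* Define $\phi:X\to\bar X$ by $Q=H_+\oplus H_-$ and $x=(x_+a_+,x_-a_-)$, where $a_\pm$ are the positive and negative parts of $a$. The objects with $\pi=0$ form submonoids $\mathcal V^2\subseteq X$ and $\mathcal V\subseteq\bar X$. We claim that $\phi$ induces an equivalence
$$X\otimes_{\mathcal V^2}\mathcal V\simeq\bar X.\tag{3.3}$$

For a finite nonempty set $F\subset(0,1)$, put $\lambda=\min F$. Let $\mathcal R_F\subseteq\mathcal R(A)$ be the open set where the spectrum of $|\pi(a)|$ misses $F$. Let $X_F\subseteq X$ be the part over $\mathcal R_F$ where $x_\pm$ is injective on $\{\pm a>\lambda\}$. Define $\bar X_F$ likewise, using $\{|a|>\lambda\}$.

These sets are open and invariant under $\mathcal V^2$ and $\mathcal V$ respectively. The sets indexed by singletons cover $X$ and $\bar X$, and the others are their finite intersections. So $X=\operatorname{colim}X_F$ and $\bar X=\operatorname{colim}\bar X_F$, by descent for open covers [DI].

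Over $\mathcal R_F$, the spectral subspaces just used are vector bundles. Taking the orthogonal complements of their images gives equivariant equivalences
$$X_F\simeq\mathcal R_F\times\mathcal V^2,\qquad\bar X_F\simeq\mathcal R_F\times\mathcal V,$$
under which $\phi$ is $\mathrm{id}\times\oplus$. So (3.3) holds for each $F$. Relative tensor products preserve colimits, which proves the claim.

*Step 3: descent.* Suppose $v=\beta+\rho[1]$ is representable over $A'$. Pull the point back to $X'$, and use Lemma 2.2 to extend it to a point $\tilde\chi$ of $X$. Let $f_\pm\in\Bbbk[[z]]$ be the restrictions of $\tilde\chi$ to the two factors of $\mathcal V^2$.

Put $d=\dim\pi_0$. Since $\pi_0(a)$ has a kernel, there is an object $\xi_0$ of $X$ over $\pi_0$ with $\dim H_++\dim H_-=d-1$. Adding a line to either $H_+$ or $H_-$ gives an object that lifts to $X'$. By (3.1),
$$\tilde\chi(\xi_0)f_\pm=\kappa_\pm z^{\rho d},\qquad\kappa_\pm\ne0 .$$

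Multiply $\tilde\chi$ by the point $(\kappa_+/\kappa_-)^{\dim H_-}$. This changes no logarithmic derivative, and it makes $f_+=f_-$. The restriction of $\tilde\chi$ to $\mathcal V^2$ now factors, up to homotopy, through $\oplus:\mathcal V^2\to\mathcal V$. By (3.3), $\tilde\chi$ is the pullback of a point $\bar\chi$ of $\bar X$. Let $\chi$ be the pullback of $\bar\chi$ along the monoid map
$$\sigma:\mathcal R(A)\to\bar X,\qquad\sigma(\pi)=(\pi,H,\mathrm{id}).$$

*Step 4: $\chi$ represents $v$.* Let $\xi$ be a family in $\mathcal R(A)$ with bundle $E$. Consider the following two families in $X$:
$$\eta_1=(\xi,E,E,\mathrm{id},\mathrm{id})\oplus(\xi_0\otimes E),\qquad\eta_2=(0,0,E,0,0)\oplus(\xi_0\otimes E).$$
For $\eta_1$, both $H$ and $H_+\oplus H_-$ are isomorphic to $E^{\oplus(d+1)}$. For $\eta_2$, both are isomorphic to $E^{\oplus d}$. So both families lift to $X'$.

The segment from $(a_+,a_-)$ to $(1,0)$ consists of maps $E\to E\oplus E$ that are injective on $\{|a|\ge1\}$. It gives a homotopy $\phi\eta_1\simeq\sigma\xi\oplus\phi\eta_2$. Hence $\chi(\xi)=\tilde\chi(\eta_1)/\tilde\chi(\eta_2)$ is invertible, and
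$$\mathrm D\chi(\xi)=\Omega\big((\xi\oplus(\pi_0\otimes E))_*v\big)-\Omega\big((\pi_0\otimes E)_*v\big)=\Omega(\xi_*v).$$
Thus $v$ is representable over $A$, and $\rho\ge c$. ∎

### 3.3. Adding a point evaluation

**Proposition 3.4.** *Let $\pi_0$ be a representation of dimension $d\ge1$. Let $C$ be the full unital free product of $n$ copies of $A$, with inclusions $\iota_i$. Define*
$$\psi:A\to M_{n+d}(C),\qquad\psi(x)=\operatorname{diag}\big(\iota_1(x),\dots,\iota_n(x),\pi_0(x)\otimes1_C\big).$$

1. *The pair $(M_{n+d}(C),\psi_*\beta)$ is $\frac{n}{n+d}c$-obstructed.*
2. *If $\pi_0(x)\ne0$, then $\psi(x)$ is full.*
3. *If $\pi_0(x)$ is not invertible, then $\psi(x)$ is a limit of invertible elements.*

*Proof.* (1) Under $K_0(M_{n+d}(C))=K_0(C)$, the class $\psi_*\beta$ is $\sum_i\iota_{i*}\beta$, and the unit is $(n+d)[1_C]$. Amplification is a monoid map $\mathcal R(C)\to\mathcal R(M_{n+d}(C))$. So it suffices to show that $\rho\ge nc$ whenever a point $\chi'$ of $\mathcal R(C)$ represents $\sum_i\iota_{i*}\beta+\rho[1_C]$.

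The monoid $\mathcal R(C)$ is obtained from $\mathcal R(A)^n$ by adjoining $n-1$ unitaries between the underlying spaces. Apply Lemma 2.2 a total of $n-1$ times. Its hypothesis holds each time because of the object $(\pi_0,\dots,\pi_0)$. We obtain points $\chi_i$ of $\mathcal R(A)$ such that
$$\chi'(\xi_1,\dots,\xi_n)=\prod_i\chi_i(\xi_i)$$
whenever the $\xi_i$ act on the same bundle. By (3.1), we can write $\chi_i(\pi_0)=z^{m_i}g_i$, with $g_i(0)\ne0$ and $\sum_im_i=\rho d$.

Let $\xi$ be a family with bundle $E$. Both $\xi^{\oplus d}$ and $\pi_0\otimes E$ act on $E^{\oplus d}$. Compare the tuple whose entries all equal $\pi_0\otimes E$ with the tuple in which the $i$th entry is replaced by $\xi^{\oplus d}$. This shows that $\chi_i(\xi)$ is invertible. Since $(\pi_0\otimes E)_*\beta=0$, it also shows that
$$d\,\mathrm D\chi_i(\xi)-d\,\Omega(\xi_*\beta)=\mathrm D\chi_i(\pi_0\otimes E)=m_i\Omega(E)+\mathrm D\big(g_i(E)\big).$$
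The last equality is (2.1), applied to the pullback of $\chi_i$ along $V\mapsto\pi_0\otimes V$.

Put $h_i=(g_i/g_i(0))^{-1/d}\in\Bbbk[[z]]$. The point $\xi\mapsto\chi_i(\xi)h_i(E_\xi)$ represents $\beta+(m_i/d)[1]$. Hence $m_i/d\ge c$ for every $i$, and $\rho\ge nc$.

(2) The matrix $\psi(x)$ has a nonzero scalar entry.

(3) We use the familiar nilpotent trick; compare [EHT]. After multiplying on both sides by invertible scalar matrices, $\psi(x)$ becomes the direct sum of a scalar matrix and $\operatorname{diag}(\iota_1(x),\dots,\iota_n(x),0)$. The product of the latter with a cyclic permutation matrix is nilpotent, and hence a limit of invertible elements. ∎

### 3.4. Imposing a trace inequality

**Proposition 3.5.** *Let $e,f$ be projections over $A$ with $\operatorname{rank}\pi_0(e)<\operatorname{rank}\pi_0(f)$ for some representation $\pi_0$. There is a homomorphism $A\to A'$ such that $(A',\beta)$ is $c$-obstructed and $\tau(e)\le\tau(f)$ for every tracial state $\tau$ of $A'$.*

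*Proof.* Put $d=\dim\pi_0$. Replacing $e$ and $f$ by equal multiples, we may assume that the difference $m$ of the two ranks exceeds $cd$. Obtain $A'$ by universally adjoining the entries of a matrix $w$ with $w^*w=e$ and $fw=w$.

Suppose $v=\beta+\rho[1]$ is representable over $A'$, with $\rho<c$. Let $X'$ be the monoid of pairs $(\pi,T)\in\mathcal R(A)\times\mathcal V$ together with a unitary $\operatorname{ran}\pi(e)\oplus T\to\operatorname{ran}\pi(f)$. It maps to $\mathcal R(A')$. By Lemma 2.2, the resulting point of $X'$ comes from a point $\chi$ of $\mathcal R(A)$ and a series $g\in\Bbbk[[z]]$.

Evaluating at $\pi_0$ gives $\chi(\pi_0)g^m=\kappa z^{\rho d}$. Since $m>\rho d$, the series $g$ is a unit. Hence
$$\chi_1(\xi)=\chi(\xi)\cdot g(\xi_*f)\cdot(1/g)(\xi_*e)$$
defines a point of $\mathcal R(A)$. If the bundle $\xi_*e$ embeds in $\xi_*f$, then $\xi$ lifts to $X'$. In that case $\chi_1(\xi)$ is invertible and $\mathrm D\chi_1(\xi)=\Omega(\xi_*v)$.

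For an arbitrary family $\xi$ and large $k$, both $\xi\oplus\pi_0^{\oplus k}$ and $\pi_0^{\oplus k}$ have this property, because the difference of ranks exceeds the dimension of the base. Dividing the two values shows that $\chi_1$ represents $v$, a contradiction. ∎

## 4. Proof of Theorem A

Start with $A_0=C(S^2\times S^2)$ and with $q\in M_4(A_0)$ and $\beta$ as in Lemma 3.1. We construct separable subhomogeneous algebras $A_0\to A_1\to\cdots$ such that $(A_i,\beta)$ is $c_i$-obstructed for some $c_i>1$.

When $A_i$ has been constructed, choose countable dense sets of its elements $x$, its positive elements $y$, its self-adjoint elements $a$ and its projections $e$. Schedule the tasks below, one per stage, so that each is eventually performed on the image of the element in the current algebra. After each task, apply Lemma 3.2 to return to a subhomogeneous algebra. Recall that in a subhomogeneous algebra, finite-dimensional irreducible representations detect both nonzero elements and non-invertible elements.

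1. If $x$ is not invertible, apply Proposition 3.4 with $\pi_0(x)$ not invertible. Choose $n$ so large that the obstruction constant stays above $1$.
2. If $(y-\frac12)_+\ne0$, apply Proposition 3.4 in the same way to make this element full.
3. If $a$ is not invertible, apply Proposition 3.3.
4. For each rational $k/l\in(0,1)$, do the following. If $l\cdot\operatorname{rank}\pi_0(e)<k\dim\pi_0$ for some $\pi_0$, apply Proposition 3.5 to $e^{\oplus l}$ and $1_k$. Afterwards, all tracial states satisfy $\tau(e)\le k/l$. If there is no such $\pi_0$, then all tracial states already satisfy $\tau(e)\ge k/l$, since the extreme ones come from irreducible representations.

The outcome of each task persists under unital homomorphisms. Let $B=\varinjlim A_i$. It is separable, unital and approximately subhomogeneous.

**Stable rank one.** By task 1, the closure of the invertible elements contains a dense set.

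**Simplicity.** Let $I$ be a nonzero ideal, and choose a positive element of $I$ of norm one. The image of some scheduled $y$ lies within $\frac14$ of it. The image of $(y-\frac12)_+$ is then nonzero and belongs to $I$. It is full by task 2, so $I=B$.

**Real rank zero.** Let $a$ be a scheduled self-adjoint element that is not invertible in $B$. Then $B$ contains $P$ and $y_\pm$ satisfying (3.2). Put $y=y_++y_-$, so that $y^*y=b_++b_-$. Let $y=w|y|$ be the polar decomposition in $B^{**}$.

We use Pedersen's theorem [Pe]: if $y$ is a limit of invertible elements and $\varepsilon>0$, then some unitary $U\in B$ agrees with $w$ on the spectral projection $1_{(\varepsilon,\infty)}(|y|)$. For $\varepsilon=1$, this projection is $E_++E_-$, where $E_\pm=1_{(2,\infty)}(\pm a)$. Since $yE_\pm=y_\pm E_\pm$, we have $PwE_+=wE_+$ and $PwE_-=0$. Therefore
$$E_+\le U^*PU\le1-E_- .$$

Put $S=2U^*PU-1$ and $a'=(a-2)_+-(-a-2)_+$. Then $a'+S=S(|a'|+1)$ is self-adjoint, invertible and within $3$ of $a$. So every self-adjoint element of $B$ has distance at most $3$ from the invertible self-adjoint elements. By scaling, that distance is zero.

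**Unique trace.** Each $A_i$ has a tracial state, so $B$ has one. By task 4, no rational number lies strictly between the values of two tracial states on a projection. So any two agree on projections, and by real rank zero they are equal.

**Failure of comparison.** The class $[q]-[1]=\beta+[1]$ is not representable over any $A_i$, because $c_i>1$. So it is not positive in any $K_0(A_i)$, and therefore not in $K_0(B)$.

The bundle $q$ has rank two, so $\tau(q)=2$. A bundle of rank three on $S^2$ contains a trivial bundle of rank two, so $1_4\precsim q^{\oplus3}$ already over $A_0$. ∎

## 5. Proof of Theorem B

In this section representations may be infinite-dimensional. Call a homomorphism $A\to B$ *conservative* if it has the following properties.

- (i) It reflects $\precsim$ and $\sim$ for projections in matrix algebras over $A$.
- (ii) Let $a\in A^m$ be a column and let $f\in A$. If $a+wf$ is left invertible for some $w\in B^m$, then the same holds for some $w\in A^m$.

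Compositions of conservative maps are conservative. If compatible maps $A\to B_n$ are conservative, then so is $A\to\varinjlim B_n$, since the relations involved hold at a finite stage. Property (ii) implies $\operatorname{sr}(A)\le\operatorname{sr}(B)$, because the Bass and topological stable ranks of a C\*-algebra agree [HV].

A positive contraction $h$ *separates* positive elements $b_+,b_-$ if $hb_+=b_+$ and $hb_-=0$. For a separated pair in $A$, let $A\langle b_\pm\rangle$ be the universal C\*-algebra generated by $A$ and a projection $P$ with
$$Pb_+=b_+,\qquad Pb_-=0 .$$
It contains $A$, since in any representation of $A$ one may take $P$ to be the support projection of $b_+$. A *polynomial* is an element of the algebra generated by $A$ and $P$.

**Lemma 5.1.** *The inclusion $A\to A'=A\langle b_\pm\rangle$ is conservative.*

*Proof.* Let $p\in M_k(A)$ and $q\in M_l(A)$ be projections. Let $x\in qM_{l,k}(A')p$ have polynomial entries and be left invertible, meaning that $x^*x$ is invertible in the corner of $p$. We deform $x$, through left invertible elements, to a matrix over $A$.

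*Linearization.* Give each occurrence of $P$ in $x$ its own coordinate, ordering the occurrences in each monomial from right to left. This produces matrices $D=qDp$, $C=qC$, $F=Fp$ and $N$ over $A$, with $N\in M_n(A)$ strictly lower triangular, such that in every representation of $A'$
$$x\xi=D\xi+C\eta,\quad\text{where $\eta$ is the unique solution of }\eta=P(F\xi+N\eta).\tag{5.1}$$
Here $P$ acts on each coordinate.

In a representation of $A$ on $\mathcal H$, call $(\xi,\eta,\eta')\in p\mathcal H^k\oplus\mathcal H^n\oplus\mathcal H^n$ a *solution* if
$$\eta+\eta'=F\xi+N\eta,\qquad D\xi+C\eta=0,\qquad b_-\eta=0,\qquad b_+\eta'=0 .$$
Its *Gram matrix* is $(\langle\eta_j,\eta_i'\rangle)_{ij}\in M_n(\mathbb C)$.

Suppose a solution has Gram matrix zero. Let $P$ project onto the closed span of $b_+\mathcal H$ and the $\eta_j$. This space is orthogonal to $b_-\mathcal H$ and to every $\eta_i'$. So we obtain a representation of $A'$ with $P\eta=\eta$ and $P\eta'=0$. By (5.1), $x\xi=0$. Hence $\xi=0$, and then $\eta=\eta'=0$.

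*Separation.* The vector states of solutions of norm one are exactly the states of $M_{k+2n}(A)$ that vanish on $Z^*Z$, where $Z$ is the matrix of all the linear conditions above. The corresponding Gram matrices therefore form a compact convex set, and this set misses $0$. Hence there is $T\in M_n(\mathbb C)$ with
$$\operatorname{Re}\langle T\eta,\eta'\rangle>0\quad\text{for every nonzero solution.}\tag{5.2}$$

By compactness, (5.2) is an open condition on $T$. Generic matrices have triangular factorizations, so we may assume $T=T_1^*T_2$ with $T_1,T_2$ invertible and lower triangular. After multiplying $T_2$ by a scalar close to $1$, we may also assume that $S=-T_1^{-1}T_2$ has no real diagonal entry.

*Deformation.* Let $g\in A'$ be any positive contraction separating $b_+,b_-$. The matrix
$$W_g=(1-N)g+(1-g)S$$
is lower triangular. Its diagonal entries $g+(1-g)S_{ii}$ are invertible, so $W_g$ is invertible. Put
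$$x_g=D+CgW_g^{-1}F .$$

Suppose $x_g\xi=0$ and $p\xi=\xi$ in some representation of $A'$. Put $\zeta=W_g^{-1}F\xi$. Then $(\xi,g\zeta,(1-g)S\zeta)$ is a solution, and
$$\langle Tg\zeta,(1-g)S\zeta\rangle=-\langle g(1-g)T_2\zeta,T_2\zeta\rangle\le0 .$$
By (5.2), $\xi=0$. So $x_g$ is injective on the range of $p$ in every representation, which means that it is left invertible.

By (5.1), $x_P=x$. If $h\in A$ separates $b_+,b_-$, then $x_h$ is a matrix over $A$. Moving $g$ along the segment from $P$ to $h$ gives the deformation.

*Conclusion.* If $p\precsim q$ over $A'$, approximate an implementing partial isometry by such an $x$. The polar decomposition of $x_h$ gives $p\precsim q$ over $A$.

If $p\sim q$ over $A'$, we may take $x$ with range projection $q$. The range projections of the $x_g$ form a continuous path of subprojections of $q$, so they all equal $q$. Hence $p\sim q$ over $A$.

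For (ii), take $x=a+wf$ with $w$ polynomial, and linearize $w$. Then $D=a+D_0f$ and $F=F_0f$ for matrices $D_0,F_0$ over $A$. So $x_h=a+w'f$ with $w'\in A^m$. ∎

**Lemma 5.2.** *If $A$ is simple, separable and infinite-dimensional, then $A\langle b_\pm\rangle$ has a simple quotient $A''$ such that $A\to A''$ is conservative.*

*Proof.* For a positive contraction $k\in A$, put $k^+=(3k-2)_+$ and $k^-=(1-3k)_+$. This is a separated pair. If $k$ separates $b_+,b_-$, then $k^\pm b_\pm=b_\pm$, so $A\langle k^\pm\rangle$ is a quotient of $A\langle b_\pm\rangle$.

*Claim.* For each polynomial expression $y(P)$, there is a $k$ separating $b_+,b_-$ for which one of the following holds:

- $\|y(P)\|\le1$ in $A\langle k^\pm\rangle$;
- $\|y(P)\|>1$ in every nonzero quotient of $A\langle k^\pm\rangle$.

We first record an estimate. In $A\langle k^\pm\rangle$, the projection $P$ equals $1$ where $k>\frac23$ and $0$ where $k<\frac13$. Considering these two spectral subspaces and their complement gives $(P-k)^2\le5k(1-k)$. Telescoping $y(P)-y(k)$ then gives
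$$|y(P)-y(k)|^2\le e(k):=M\sum_lw_l(k)^*k(1-k)w_l(k),\tag{5.3}$$
where the constant $M$ and the finitely many polynomials $w_l$ depend only on $y$.

Now let $h$ separate $b_+,b_-$. If $k=h$ does not satisfy the first alternative, there are a separable representation $\pi$ of $A\langle h^\pm\rangle$ and a unit vector $\xi$ with $\|\pi(y(P))\xi\|>1$.

Nonzero representations of $A$ are faithful and contain no nonzero compact operators. By Voiculescu's theorem [Vo], any two such representations on separable spaces are approximately unitarily equivalent. So $\pi|_A$ is a point-norm limit of irreducible representations $\pi_m$. By Kaplansky's density theorem, there are positive contractions $g_m\in A$ with $\pi_m(g_m)\to\pi(P)$ strongly. Put
$$k_m=h^++(1-h^+-h^-)^{1/2}g_m(1-h^+-h^-)^{1/2}.$$
Each $k_m$ is a positive contraction separating $b_+,b_-$, and $\pi_m(k_m)\to\pi(P)$ strongly. For large $m$, the element $k=k_m$ and the state $\omega=\langle\pi_m(\cdot)\xi,\xi\rangle$ therefore satisfy
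$$\omega\big(y(k)^*y(k)\big)^{1/2}-\omega\big(e(k)\big)^{1/2}>1 .$$
Every nonzero quotient of $A\langle k^\pm\rangle$ contains $A$, so $\omega$ extends to a state on it. By (5.3), $\|y(P)\|>1$ in that quotient. This proves the claim.

Apply the claim successively to a dense sequence of polynomials, each time replacing $b_\pm$ by $k^\pm$. Let $A''$ be the limit of the resulting quotients. The map $A\to A''$ is conservative by Lemma 5.1. Each listed polynomial of norm greater than $1$ in $A''$ has norm greater than $1$ in every nonzero quotient of $A''$. By density, $A''$ has no nonzero proper ideal. ∎

**Proof of Theorem B.** If $A$ is finite-dimensional, take $B=A$. Otherwise, let $a\in A$ be self-adjoint. The pair $b_\pm=(\pm a-1)_+$ is separated. In $A\langle b_\pm\rangle$, the element
$$b_+-b_-+(2P-1)=(2P-1)(1+b_++b_-)$$
is self-adjoint, invertible and within $2$ of $a$.

Iterate this construction, scheduling a countable dense set of self-adjoint elements from every stage. If $A$ is simple, pass at each stage to the quotient given by Lemma 5.2. The limit $B$ is separable and contains $A$, and it is simple if $A$ is. It has real rank zero by scaling, as in Section 4. The inclusion $A\to B$ is conservative by Lemmas 5.1 and 5.2. ∎

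**Proof of Corollary C.** An infinite projection $p$ in a simple C\*-algebra satisfies $p\oplus p\precsim p$ [Cu]. So, in the simple case of Theorem B, finite projections over $A$ remain finite over $B$.

(1) Apply Theorem B to Rørdam's simple separable algebra with a finite and an infinite projection [R1].

(2) Apply Theorem B to Villadsen's simple unital AH algebras of prescribed stable rank [V2]. These are stably finite.

(3) We have $\pi_4(U(2))=\mathbb Z/2$ and $\pi_4(U(4))=0$. So $S^5$ carries a nontrivial complex bundle $q$ of rank two, while all its bundles of rank four are trivial. With $p=1_2$, this gives $p\oplus p\sim p\oplus q\sim q\oplus q$ and $p\not\sim q$. Apply Theorem B to $C(S^5)$. Finally, unital C\*-algebras of real rank zero are exchange rings [AGOP]. ∎
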